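\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The logarithmic two-point Weyl law at low regularity]{The logarithmic two-point Weyl law under Ricci bounds and at low regularity, with a matching lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the two-point Weyl law with remainder $O(\lambda^{n-1}/\log\lambda)$ on complete manifolds without conjugate points, with a constant that depends only on the dimension and a bound for the Ricci curvature. The proof uses no parametrix. It applies uniformly to a class of $C^{1,\alpha}$ metrics, for any $\alpha>0$, which contains all closed $C^{1,1}$ manifolds without conjugate points and all closed nonpositively curved $C^{1,\alpha}$ manifolds. The estimate is false for $C^1$ metrics. Within this class the logarithm is optimal: every closed hyperbolic surface has conformal perturbations, without conjugate points and converging to it in $C^{1,\alpha}$ for $\alpha<\frac12$, whose remainders reach $c\lambda/\log\lambda$.
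\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a complete, connected Riemannian manifold of dimension $n\ge2$, with Laplacian $\Delta_g\ge0$, and put $P=\sqrt{\Delta_g}$. The \emph{spectral function} $E_\lambda(x,y)$ is the kernel of $1_{[0,\lambda]}(P)$. The two-point Weyl law compares it with its Euclidean counterpart:
\begin{equation}\label{weyl}
E_\lambda(x,y)=E^0_\lambda(d(x,y))+R_\lambda(x,y),\qquad E^0_\lambda(r)=\frac1{(2\pi)^n}\int_{|\xi|\le\lambda}e^{ir\xi_1}\,d\xi .
\end{equation}

For smooth closed $M$, H\"ormander \cite{Hor} proved $R_\lambda=O(\lambda^{n-1})$, and Canzani and Hanin \cite{CH} obtained $o(\lambda^{n-1})$ near points that are not self-focal. When there are no conjugate points, B\'erard \cite{Ber} and Bonthonneau \cite{Bon} gained a factor $1/\log\lambda$ on the diagonal. Keeler \cite{Kee} extended this gain to all pairs $x,y$ and to derivatives. Canzani and Galkowski \cite{CG} later obtained logarithmic gains under weaker dynamical hypotheses. Logarithmically improved bounds for spectral projections are known on nonpositively curved manifolds of bounded geometry \cite{HSTZ} and on closed manifolds without conjugate points \cite{Zha}.

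These logarithmic results rely on a parametrix or a smooth pseudodifferential calculus at times $c\log\lambda$, and their constants involve many derivatives of the metric. For irregular coefficients, the results we know concern the unimproved order; see \cite{BI,Mik} for the counting function and \cite{Smi} for spectral clusters. Our first theorem shows that a bound on the Ricci curvature is enough for the logarithmic gain.

\begin{thm}\label{T1}
There are $C,\ve,\lambda_0>0$, depending only on $n$, with the following property. If $(M,g)$ is smooth and complete, has no conjugate points, and satisfies $|\mathrm{Ric}|\le n-1$, then
\begin{equation}\label{main}
|R_\lambda(x,y)|\le\frac{C\lambda^{n-1}}{\log\lambda}\qquad\text{whenever }\lambda\ge\lambda_0\text{ and }\inj(x),\inj(y)\ge\lambda^{-\ve}.
\end{equation}
\end{thm}

Thus $M$ may be noncompact, and it may collapse arbitrarily away from $x$ and $y$. Theorem \ref{T1} is a special case of a statement about rough metrics. Let $0<\alpha<1$ and $K\ge2$. We call a complete $C^1$ metric on a $C^2$ manifold $M$ \emph{$(\alpha,K)$-admissible} if the universal cover $X$ has the following two properties.
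\begin{itemize}
\item[(G)] Each point is the center of a chart onto $\{|z|<1/K\}\subset\R^n$ in which $g_{ij}(0)=\delta_{ij}$, $\partial g_{ij}(0)=0$, and $|\partial g_{ij}(z)-\partial g_{ij}(w)|\le K|z-w|^\alpha$.
\item[(H)] If a broken geodesic with minimizing sides has length $L$ and total turning angle $\omega$, then its endpoints are at distance at least $L-Ke^{KL}\omega$.
\end{itemize}
For smooth metrics, the case $\omega=0$ of (H) is the absence of conjugate points. For rough metrics, we take ``no conjugate points'' to mean that all geodesics of $X$ minimize, and $\inj(x)$ to be half the least distance between two lifts of $x$.

\begin{thm}\label{T2}
Estimate \eqref{main} holds for every $(\alpha,K)$-admissible metric, with $C,\ve,\lambda_0$ depending only on $n,\alpha,K$. The following metrics are admissible:
\begin{itemize}
\item[(a)] those of Theorem \ref{T1}, with $K=K(n,\alpha)$;
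\item[(b)] $C^{1,1}$ metrics without conjugate points on closed manifolds;
\item[(c)] locally $\mathrm{CAT}(0)$ metrics of class $C^{1,\alpha}$ on closed manifolds.
\end{itemize}
\end{thm}

In case (c), geodesics may branch, so there need not be a geodesic flow. One cannot take $\alpha=0$ there; see Appendix \ref{AppB}. For smooth closed manifolds, the derivative bounds of \cite{Kee} also follow from our proof (Remark \ref{deriv}).

It is natural to ask whether $1/\log\lambda$ is the true order. On negatively curved surfaces, the lower bound of Jakobson and Polterovich \cite{JP} is $\lambda^{1/2}$ times a power of $\log\lambda$. In the setting of Theorem \ref{T2} we can close this gap.

\begin{thm}\label{T3}
Let $(M,g_0)$ be a closed hyperbolic surface and let $x\in M$. There are $c,C,K>0$ and, for every large $\lambda$, a smooth metric $g_\lambda$ conformal to $g_0$ with the following properties. It has no conjugate points, it is $(\frac12,K)$-admissible, and its remainder satisfies
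\[
\sup_{|\mu-\lambda|\le C}|R_\mu(x,x)|\ge\frac{c\lambda}{\log\lambda}.
\]
Moreover, $g_\lambda\to g_0$ in $C^{1,\alpha}$ for every $\alpha<\frac12$.
\end{thm}

So the order in Theorem \ref{T2} is optimal for $n=2$ and $\alpha\le\frac12$. The metrics $g_\lambda$ vary with $\lambda$, and we have no uniform bound on their curvature. We do not decide whether the logarithm is optimal for a single smooth metric, or under the hypotheses of Theorem \ref{T1}. We also do not know whether (H) follows from (G) and the absence of conjugate points.

\subsection{Outline of the Proofs}
As in \cite{Ber,Kee}, we smooth $E_\lambda$ at scale $1/\log\lambda$ and lift to $X$. We then decompose dyadically in the time variable.

At a small time scale $\tau$, the rescaled metric is within $\kappa\approx\tau^{1+\alpha}$ of the Euclidean one. Direct perturbation theory loses a full power of the frequency. We recover it by integrating by parts with rotations and dilations, which are symmetries up to $O(\kappa)$.

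At longer time scales, waves follow approximate solutions of the geodesic equation. This is a quantitative form of the propagation results for rough metrics in \cite{BDL,Roz}. By (H), all approximate geodesics from $y$ to $x$ arrive in nearly the same direction, which saves a power of $\lambda$.

For Theorem \ref{T3}, we perturb $g_0$ in tubes of width about $\lambda^{-1/2}$ around the middles of the loops of length about $\log\lambda$, so that a fixed fraction of the wave leaving $x$ returns in phase. Aligning the phases of loops is also the idea behind \cite{JP}, where it is done by choosing $\lambda$. Returns at logarithmic times are familiar for quantum cat maps \cite{FND}. To avoid creating conjugate points we need a discrepancy bound without logarithmic loss, which we obtain from \v Sid\'ak's inequality in the manner of Gluskin \cite{Glu} and Talagrand \cite{Tal}.

\subsection{Organization of the Paper}
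Section \ref{S2} reduces \eqref{main} to two propositions, which are proved in Sections \ref{S3} and \ref{S4}. Section \ref{S5} proves Theorem \ref{T3}. Appendix \ref{AppA} verifies (a)--(c), and Appendix \ref{AppB} gives the $C^1$ counterexample.

\section{Reduction to the Universal Cover}\label{S2}

In Sections \ref{S2}--\ref{S4}, $M$ is $(\alpha,K)$-admissible, $\lambda$ is large, and constants depend only on $n,\alpha,K$ unless otherwise indicated. We write $\|\cdot\|$ for the $L^2$ norm and $(\cdot,\cdot)$ for the bilinear pairing.

By (G) and the transformation law for Christoffel symbols, the transition maps are bounded in $C^2$. A ball of radius $T$ in $X$ is covered by $Ce^{CT}$ balls of a fixed small radius. Interior elliptic estimates on balls of radius comparable to $1/\mu$ give, in the charts and for some $N_0=N_0(n)$,
\begin{equation}\label{ell}
|\partial^kv(x)|\le C\mu^{\frac n2+k}\|(1+\mu^{-2}\Delta_g)^{N_0}v\|,\qquad k\le2,\quad\mu\ge\max\{1,1/\inj(x)\}.
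\end{equation}
In particular, a rapidly decreasing function $m(P)$ has a continuous kernel. Its Euclidean kernel at distance $r$ is
\begin{equation}\label{flat}
m^0(r)=\int_0^\infty m(s)s^{n-1}J(sr)\,ds,\qquad |J(u)|+|J'(u)|\le C\langle u\rangle^{-1/2},
\end{equation}
where $J$ is a multiple of the Fourier transform of the sphere. We also have $|E^0_\lambda(r)|\le C\lambda^{\frac{n-1}2}r^{-\frac{n+1}2}$.

Fix an even $\phi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and define
\[
S_{\lambda,\tau}(s)=\frac1\pi\int\phi(t/\tau)\frac{\sin\lambda t}t\cos ts\,dt,\qquad m_{\chi,\mu}(s)=\int\chi(t)e^{i\mu t}\cos ts\,dt .
\]
For $s\ge0$ we have
\begin{equation}\label{step}
S_{\lambda,\tau}(s)-1_{[0,\lambda]}(s)=\Psi(\tau(s-\lambda))-\Psi(\tau(s+\lambda)),
\end{equation}
where $\Psi$ is bounded, rapidly decreasing, and odd away from $0$. The dyadic differences are
\[
W_{\lambda,\tau}(s):=S_{\lambda,\tau}(s)-S_{\lambda,\tau/2}(s)=m_{\chi,\lambda\tau}(\tau s),\qquad \chi(t)=\frac{\phi(t)-\phi(2t)}{i\pi t},
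\]
and this $\chi$ is supported in $\frac12\le|t|\le2$. The next two propositions concern kernels on $X$ and are uniform in $x,y\in X$.

\begin{prop}\label{short}
There are $\tau_0,C_0>0$ such that, for $0<\delta<\frac14$ and $\lambda^{-1+\delta}\le\tau\le\tau_0$,
\begin{align*}
|W_{\lambda,\tau}(P)(x,y)-W^0_{\lambda,\tau}(d(x,y))|&\le C_\delta\tau^\alpha\lambda^{n-1+2\delta},\\
|S_{\lambda,\tau}(P)(x,y)-S^0_{\lambda,\tau}(d(x,y))|&\le C_\delta\tau^\alpha\lambda^{n-1}(\lambda\tau)^{C_0}.
\end{align*}
\end{prop}

\begin{prop}\label{long}
There is $\ve_1\in(0,\frac18)$ such that $|W_{\lambda,\tau}(P)(x,y)|\le C\lambda^{n-1-\ve_1}$ for $\lambda^{-\ve_1}\le\tau\le\ve_1\log\lambda$.
\end{prop}

\begin{proof}[Proof of \eqref{main}]
Let $1\le T\le\ve_1\log\lambda$. Among the numbers $2^{-j}T$, choose $\tau_1\in[\lambda^{-1+\delta},2\lambda^{-1+\delta})$ and $\tau_2\in[\lambda^{-\ve_1},2\lambda^{-\ve_1})$. Write $S_{\lambda,T}$ as $S_{\lambda,\tau_1}$ plus $O(\log\lambda)$ dyadic differences. Apply Proposition \ref{short} up to $\tau_2$, with $\delta$ small, and Proposition \ref{long} beyond $\tau_2$. This shows that $S_{\lambda,T}(P)(x,y)$ equals $S^0_{\lambda,\tau_2}(r)$, where $r=d(x,y)$, up to an error smaller than $\lambda^{n-1}$ by a fixed power.

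If $r\ge1$, then $S^0_{\lambda,\tau_2}(r)=0$ and $E^0_\lambda(r)=O(\lambda^{\frac{n-1}2})$. If $r\le1$, then $|\partial_s(s^{n-1}J(sr))|\le Cs^{n-\frac32}$ for $s\ge1$. The oddness of $\Psi$ then gives $S^0_{\lambda,\tau_2}(r)-E^0_\lambda(r)=O(\tau_2^{-2}\lambda^{n-\frac32})$. Hence, for some $\ve_2\in(0,\frac14)$,
\begin{equation}\label{cover}
S_{\lambda,T}(P)(x,y)=E^0_\lambda(d(x,y))+O(\lambda^{n-1-\ve_2})\qquad\text{on }X .
\end{equation}

Now let $x,y\in M$ be as in \eqref{main}, and put $T=c\log\lambda$. By finite propagation speed, the kernel on $M$ is the sum of the kernels on $X$ over the lifts of $y$ within distance $2T$ of a fixed lift of $x$. There are at most $C\lambda^{n\ve}e^{CT}$ such lifts, and all but a nearest one are at distance at least $\lambda^{-\ve}$. So, if $c$ and $\ve$ are small,
\begin{equation}\label{base}
S_{\mu,T}(P)(x,y)=E^0_\mu(d(x,y))+O(\lambda^{n-1-\ve_2/2})\qquad\text{on }M,\quad \tfrac\lambda2\le\mu\le2\lambda .
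\end{equation}

It remains to remove the smoothing. Extend $F(\mu)=E_\mu(x,x)$ to an odd nondecreasing function. By \eqref{ell}, $|F(\mu)|\le C(|\mu|+\lambda)^n$. Let $\psi\ge0$ be a Schwartz function with $\psi\ge1$ on $[-1,1]$ and Fourier support in $[-1,1]$, and put $\psi_T=\psi(T\,\cdot)$. Since $\phi(t/T)=1$ on the Fourier support of $\psi_T$, the function $\psi_T*dF$ is the convolution of $\psi_T'$ with $\mu\mapsto S_{\mu,T}(P)(x,x)$. Therefore \eqref{base} gives
\[
F(\mu+1/T)-F(\mu)\le C\lambda^{n-1}/T,\qquad |\mu-\lambda|\le\lambda/4 .
\]
The same holds at $y$. By \eqref{step} and Cauchy--Schwarz on spectral intervals of length $1/T$, the kernel of $S_{\lambda,T}(P)-1_{[0,\lambda]}(P)$ at $(x,y)$ is $O(\lambda^{n-1}/T)$. Together with \eqref{base}, this proves \eqref{main}.
\end{proof}

\begin{rmk}\label{deriv}
Suppose that $M$ is smooth and closed. For $d(x,y)\le\frac34\inj(M)$, the error in \eqref{base} has $N$th derivatives $O(\lambda^{n+N})$ for every $N$. By interpolation, its $k$th derivatives are $O(\lambda^{n-1+k-\ve_2/4})$. The last step of the proof still applies after taking $\Delta_x^j\Delta_y^l$, with an extra factor $\lambda^{2j+2l}$. Interior estimates at scale $1/\lambda$ then show that the $k$th derivatives of $R_\lambda$ are $O(\lambda^{n-1+k}/\log\lambda)$ for $d(x,y)\le\frac12\inj(M)$.
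\end{rmk}

\section{Comparison with the Euclidean Kernel}\label{S3}

Let $g_E$ be the Euclidean metric on $\R^n$. In the lemmas of this section, $g$ is a metric on $\R^n$ that equals $g_E$ outside a fixed ball, is bounded in $C^{1,\alpha}$, and satisfies $\|g-g_E\|_{C^1}\le\kappa\le\kappa_0$, with $\kappa_0$ small. For $\mu=1/h\ge1$, put
\[
\varrho=\sqrt{\det g},\qquad a^{ij}=\varrho g^{ij},\qquad H=h\Delta_g-\mu,\qquad \|v\|_{\pm1}=\|\langle hD\rangle^{\pm1}v\| .
\]
Thus $\varrho H=-h\partial_ia^{ij}\partial_j-\mu\varrho$. Pairings are taken with Lebesgue measure, and we write $z=(z_1,z')$ and $\xi=(\xi_1,\xi')$. A \emph{source of width $\theta\le1$ at $y$} is a function $f=b(hD)\delta_y$, where
\[
\operatorname{supp}b\subset\{|\xi|\le C,\ |\xi'|\le C\theta\},\qquad|\partial_{\xi_1}^k\partial_{\xi'}^\gamma b|\le C_{k,\gamma}\theta^{-|\gamma|}.
\]
We begin with a directional form of the cluster bound for Lipschitz metrics in \cite{Smi}.

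\begin{lem}\label{trace}
If $f$ is a source of width $\theta$ and $v\in H^1$, then
\[
|(v,f)|^2\le C(\theta\mu)^{n-1}\|v\|\big(\|v\|_1+\|\varrho Hv\|_{-1}\big).
\]
\end{lem}

\begin{proof}
We may assume that $|\xi'|\le\frac14$ on $\operatorname{supp}b$. Otherwise $\theta\ge c$, and we split $b$ into boundedly many pieces and rotate each one. Take an even $\psi\in C_c^\infty(\{|\xi'|<\frac12\})$ equal to $1$ on $\operatorname{supp}b$, and put $u=\psi(hD)v$. For Lipschitz $a$, Schur's test shows that $\mu[a,\psi(hD)]$ and $\partial_i[a,\psi(hD)]$ are uniformly bounded on $L^2$. Hence
\begin{equation}\label{comm}
\|\varrho H\psi(hD)v\|\le C_\psi\big(\|v\|_1+\|\varrho Hv\|_{-1}\big),
\end{equation}
where $C_\psi$ involves finitely many derivatives of $\psi$. Multiply $\mu\varrho Hu$ by $2\partial_1\bar u$, take the real part, and integrate over $z_1>s$. This gives Rellich's estimate
\[
\int_{z_1=s}\Big(a^{11}|\partial_1u|^2+\mu^2\varrho|u|^2-\sum_{i,j\ge2}a^{ij}\partial_iu\,\partial_j\bar u\Big)dz'\le C\mu^2\|u\|\big(\|u\|+\|\varrho Hu\|\big).
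\]
The left side is at least $\frac12\mu^2\|u(s,\cdot)\|^2$, because $|\xi'|\le\frac12$ on $\operatorname{supp}\psi$. Finally, $(v,f)=(u,f)$ and $\int\|f(z_1,\cdot)\|\,dz_1\le C(\theta\mu)^{\frac{n-1}2}$.
\end{proof}

The next lemma lets us replace point masses by sources. Fix a radial cutoff $0\le\beta_0\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $\beta=\beta_0(\cdot/R_0)$ and $f_y=\beta(hD)\delta_y$. For a multiplier $m$, set
\[
B_g(f,f')=(m(P)\varrho^{-1}f,f'),\qquad\text{so that}\qquad B_g(\delta_x,\delta_y)=m(P)(x,y).
\]

\begin{lem}\label{high}
Fix $R_0=R_0(n)\ge2$ sufficiently large. If $|m|\le C$, and $|m(s)|\le C_Ns^{-N}$ for $s\ge2\mu$ and all $N$, then
\[
m(P)(x,y)=B_g(f_x,f_y)+O(\kappa\mu^{n-1})+O(\mu^{-\infty}).
\]
\end{lem}

\begin{proof}
By \eqref{ell}, we may assume that $m$ is supported in $[0,2\mu]$. Let $Y<\infty$ be the supremum of $\|(1-\beta(hD))v\|_\infty$ over unit vectors $v$ in the range of $1_{[0,2\mu]}(P)$. Such $v$ are $O(\mu^{n/2})$, so it suffices to prove $Y\le C\kappa\mu^{\frac n2-1}$.

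Fix $y$. Let $\Delta^y=-g^{ij}(y)\partial_i\partial_j$ and $Q=(1-\beta(2hD))(\Delta^y)^{-1}$. Then
\[
(1-\beta(hD))v=Q(1-\beta(hD))\Delta_gv+Q(1-\beta(hD))(\Delta^y-\Delta_g)v .
\]
The convolution kernels $k$ of $Q$ and of $Q(1-\beta(hD))$ satisfy $\int|k|\le C(h/R_0)^2$ and $\int|z||k|\le Ch^3$. By \eqref{ell}, $|(\Delta^y-\Delta_g)v(z)|\le C\kappa\mu^{\frac n2+1}(1+\mu|z-y|)$. Evaluating at $y$ gives $Y\le CR_0^{-2}Y+C\kappa\mu^{\frac n2-1}$, and we absorb the first term.
\end{proof}

From now on, $m=m_{\chi,\mu}$ with $\chi$ supported in $\frac12\le|t|\le2$.

\begin{lem}\label{stab}
For two metrics $g,\tilde g$ as above and sources $f,f'$ of widths $\theta,\theta'$,
\[
|B_g(f,f')-B_{\tilde g}(f,f')|\le C\mu^n(\theta\theta')^{\frac{n-1}2}\|g-\tilde g\|_\infty .
\]
\end{lem}

\begin{proof}
Let $G_g(\sigma)=(H-\sigma)^{-1}\varrho^{-1}$, which is symmetric for the bilinear pairing. If $v=G_g(i)w$, the spectral theorem gives $\|v\|_1+\|\varrho Hv\|_{-1}\le C\|w\|_{-1}$. By Lemma \ref{trace}, duality, and the spectral theorem again,
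\begin{equation}\label{res}
\|G_g(\sigma)f\|_1\le C\langle\sigma\rangle|\operatorname{Im}\sigma|^{-1}(\theta\mu)^{\frac{n-1}2}.
\end{equation}
With $u=G_{\tilde g}(\sigma)f$ and $u'=G_g(\sigma)f'$, we have
\begin{equation}\label{id}
\big((G_{\tilde g}(\sigma)-G_g(\sigma))f,f'\big)=\int h(a^{ij}-\tilde a^{ij})\partial_iu\,\partial_ju'-(\mu+\sigma)(\varrho-\tilde\varrho)uu' .
\end{equation}
This proves the bound for resolvents, up to fixed powers of $\langle\sigma\rangle$ and $|\operatorname{Im}\sigma|^{-1}$. Since $m$ is even, $m(P)=F(H)$ with $F$ in a bounded subset of $\mathcal S(\R)$, uniformly in $\mu$. The Helffer--Sj\"ostrand formula completes the proof, using only finitely many seminorms of $F$.
\end{proof}

Write $\D_\chi=B_g-B_{g_E}$. Lemma \ref{stab} gives $\D_\chi(f_x,f_y)=O(\kappa\mu^n)$. We now gain almost a full power of $\mu$.

\begin{lem}\label{gain}
Suppose that $g(0)=g_E$ and that $g^{11}=1$ on the $z_1$-axis. If $y=(d,0)$ with $0\le d\le3$, then $|\D_\chi(f_0,f_y)|\le C_\delta\kappa\mu^{n-1+2\delta}$ for $0<\delta<\frac14$.
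\end{lem}

\begin{proof}
Let $f,f'$ be sources at $0,y$ of widths $\theta,\theta'$, and put $\A=\kappa\mu^n(\theta\theta')^{\frac{n-1}2}$. Then $\D_\chi(f,f')=O(\A)$.

Rotating $g$ through an angle $s$ about $0$ or $y$ changes it by $O(\kappa|s|)$ in $L^\infty$. Apply Lemma \ref{stab} and differentiate at $s=0$. For the generator $\Omega$ of the rotation, we get
\begin{equation}\label{rot}
\D_\chi(\Omega f,f')+\D_\chi(f,\Omega f')=O(\A).
\end{equation}
Likewise, the coefficients $g_s(z)=g(e^sz)$ differ from $g$ by $O(\kappa|s|)$, and
\[
m(P_{g_s})(z,w)=e^{ns}m(e^sP_g)(e^sz,e^sw),\qquad -r\,m_{\chi/t,\mu}'(r)=m_{i\mu\chi+\chi',\mu}(r).
\]
With $Zf=-\operatorname{div}(zf)$, differentiation gives
\begin{equation}\label{dil}
i\mu\D_\chi(f,f')=\D_{n\chi/t-\chi'}(f,f')+\D_{\chi/t}(Zf,f')+\D_{\chi/t}(f,Zf')+O(\A).
\end{equation}

\emph{Case 1: $d\le\mu^{-\delta}$.} Take $\theta=\theta'=1$. Then $Zf$ and $(1+\mu d)^{-1}Zf'$ are sources at $0$ and $y$. So \eqref{dil} writes $\D_\chi(f,f')$ as $O(\A/\mu)$ plus a bounded number of terms of the same type, with coefficients $O(\mu^{-\delta})$. After $\lceil1/\delta\rceil$ iterations we obtain $O(\A/\mu)=O(\kappa\mu^{n-1})$.

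\emph{Case 2: $d>\mu^{-\delta}$.} Split $\beta$ dyadically in $|\xi'|$. This writes $f_0$ and $f_y$ as sums of $O(1+\log\mu)$ sources of widths $\theta_j=2^j\mu^{-\frac12+\delta}$, with $|\xi'|\ge c\theta_j$ on the support of the symbol when $j\ge1$.

Consider a pair $f$ and $f'=b(hD)\delta_y$ of widths $\theta_j$ and $\theta_k$, where $k\ge\max\{j,1\}$. Let $\Omega_l=z_1\partial_l-z_l\partial_1$, and let the same symbol denote this field in the $\xi$ variables. Put $b_l=\xi_lb/(i\mu d|\xi'|^2)$. Taking Fourier transforms shows that
\[
f'=\sum_{l\ge2}\Omega_l\big(b_l(hD)\delta_y\big)-\sum_{l\ge2}(\Omega_lb_l)(hD)\delta_y .
\]
Also, $\theta_j\Omega_lf$ is a source of width $\theta_j$ at $0$. So \eqref{rot} writes $\D_\chi(f,f')$ as $O(\A/(\mu d\theta_k))$ plus terms of the same type, with coefficients $O((\mu d\theta_j\theta_k)^{-1})=O(\mu^{-\delta})$. Iterating gives
\[
|\D_\chi(f,f')|\le C\A/(\mu d\theta_k)\le C\kappa\mu^{n-1}d^{-1}\theta_k^{n-2}\le C\kappa\mu^{n-1+\delta}.
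\]
For $j>k$ we use rotations about $y$ instead.

There remains the pair $j=k=0$. Put $\theta=\theta_0$ and $\mathcal N=(\theta\mu)^{\frac{n-1}2}$. We use \eqref{id} with $\tilde g=g_E$, and suppress fixed powers of $\langle\sigma\rangle$ and $|\operatorname{Im}\sigma|^{-1}$. If $f=b(hD)\delta_0$, then $u$ has symbol $b(\xi)/(\mu(|\xi|^2-1)-\sigma)$. Differentiating this symbol, and using $h/\theta\le\theta$ and \eqref{res}, we find
\[
\|u\|_1+\|u'\|_1\le C\mathcal N,\qquad\|z_lu\|_1+\|h\partial_lu\|_1\le C\theta\mathcal N\quad(l\ge2).
\]
Let $w(z)=\varrho(z_1,0)-1$. Then $\|wf\|\le C\kappa\|z_1f\|\le C\kappa\mathcal N$, so the equation for $u$ gives
\[
\int w\big(h\nabla u\cdot\nabla u'-(\mu+\sigma)uu'\big)=(wf,u')-h\int\partial_1w\,\partial_1u\,u'=O(\kappa\mathcal N^2).
\]
Subtract this from \eqref{id}. Since $a^{11}=\varrho$ on the axis, both $a^{11}-1-w$ and $\varrho-1-w$ are $O(\kappa|z'|)$. Every other term contains a derivative $\partial_l$ with $l\ge2$, which we move onto $u$ if necessary, with an error $O(\kappa\mathcal N^2)$. The total is $O(\kappa\mu\theta\mathcal N^2)=O(\kappa\mu^n\theta^n)$. This is $O(\kappa\mu^{n-1+2\delta})$ because $n\ge2$.
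\end{proof}

\begin{proof}[Proof of Proposition \ref{short}]
All the kernels vanish if $d(x,y)>2\tau$. Otherwise, take the chart at $x$, rotate it so that $y$ is on the positive $z_1$-axis, and rescale lengths by $1/\tau$. Replace $z_1$ by $\int_0^{z_1}g^{11}(s,0)^{-1/2}ds$, and cut off $g^{ij}-\delta^{ij}$ outside the ball of radius $10$. By finite propagation speed, the cutoff does not change the kernels at $(x,y)$. We are now in the setting of Lemma \ref{gain}, with $\kappa=C\tau^{1+\alpha}$ and $\mu=\lambda\tau\ge\lambda^\delta$. The errors $O(\mu^{-\infty})$ are $O(\kappa)$. So Lemmas \ref{high} and \ref{gain} give
\[
m(P)(0,y)=m^0(d)+O(\kappa\mu^{n-1+2\delta}).
\]

We must replace $d$ by $d_g(0,y)$. On the axis, $g_{11}=1+O(\kappa^2)$, so $d_g(0,y)\le(1+C\kappa^2)d$. Conversely, let $v$ be the total variation of $z'$ along a minimizer from $0$ to $y$. Then $|z'|\le v$ on the minimizer, and its length is at least
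\[
(1-C\kappa^2)\sqrt{d^2+v^2}-C\kappa v\ge(1-C'\kappa^2)d .
\]
By \eqref{flat}, $|J(u)-J(u')|\le C\kappa$ whenever $|u-u'|\le C\kappa^2u$. Hence $m^0(d)-m^0(d_g(0,y))=O(\kappa\mu^{n-1})$. Undoing the scaling multiplies kernels by $\tau^{-n}$, which gives the first estimate.

For the second, take $m=S_{\mu,1}$. Each seminorm of the function $F$ in Lemma \ref{stab} is now bounded by a power of $\mu$. That lemma, Lemma \ref{high}, and the distance comparison give an error $O(\kappa\mu^{C})$ before rescaling.
\end{proof}

\section{Propagation for Logarithmic Times}\label{S4}

We now work on $X$, with $h=1/\lambda$, $H=h\Delta_g-\lambda$, and
\[
\Lambda=\lambda^{\ve_1},\qquad\Lambda^{-1}\le\tau\le\log\Lambda,\qquad\theta=\Lambda^{-6}.
\]
The exponents in bounds of the form $\Lambda^C$ will not depend on $\ve_1$, which is chosen last.

Let $V$ be the Hamilton field of $\frac12|\xi|_g^2$. It is of class $C^\alpha$ in the charts. Its integral curves exist by Peano's theorem, and minimizing geodesics lift to integral curves. Equip $T^*X$ with the Sasaki metric, which is continuous and is comparable to the Euclidean metric in the charts when $|\xi|$ is bounded. A \emph{path} is a piecewise absolutely continuous curve $p(t)$ in $T^*X$, with finitely many jumps allowed, including at the ends. Its \emph{cost} is $\int|\dot p-V(p)|\,dt$ plus the lengths of the jumps.

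\begin{lem}\label{cap}
There is $C_1$ such that the following holds with $\eta=\Lambda^{-C_1}$. Suppose that two paths, of cost at most $4\eta$ and with durations in $[\tau/2,2\tau]$, start over $y$ and end at $(x,\xi)$ and $(x,\tilde\xi)$, where $\theta\le|\xi|,|\tilde\xi|\le2R_0$. Then the angle between $\xi$ and $\tilde\xi$ is less than $\theta/(2R_0)$.
\end{lem}

\begin{proof}
Consider any path $(z(t),\xi(t))$ of cost at most $4\eta$ and duration $\tau'\in[\tau/4,2\tau+1]$, with $|\xi(t)|=v\in[\theta/2,3R_0]$ at some time. Then $|\xi(t)|=v+O(\eta)$ throughout. Divide the time into equal intervals $[t_j,t_{j+1}]$ of length $s\approx\eta^{1/3}$. In the chart centered at $z(t_j)$,
\[
\xi(t)=\xi(t_j)+O(\eta+s^{1+\alpha})\ \text{ on }[t_j,t_{j+1}],\qquad z(t_{j+1})=s\,\xi(t_j)+O(\eta+s^{2+\alpha}).
\]
By the geodesic equation, a minimizer from $z(t_j)$ to $z(t_{j+1})$, traversed in time $s$, has velocity $\xi(t_j)+O(s^{1+\alpha})$. These minimizers form a broken geodesic of length $v\tau'+O(\tau's)$ and total turning $O(\tau's^\alpha/\theta)$. By (H), the endpoints of $z(\cdot)$ are at distance
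\begin{equation}\label{almost}
v\tau'+O(e),\qquad e=\Lambda^C\eta^{\alpha/3}.
\end{equation}

Now let $\ell=\theta^3$. Continue the first path beyond $x$ along an integral curve of $V$ for length $\ell$, reaching a point over $z_+$. Stop the second path a time $\ell/|\tilde\xi|$ before its end, over a point $z_-$. By \eqref{almost}, $d(y,z_\pm)=d(y,x)\pm\ell+O(e)$, so $d(z_-,z_+)\ge2\ell-Ce$. If $\varphi$ is the angle in question, the chart at $x$ gives $d(z_-,z_+)\le2\ell\cos(\varphi/2)+C\ell^2+C\eta$. Thus $\varphi^2\le C(\ell+e/\ell)$, which is $O(\theta^3)$ if $C_1$ is large.
\end{proof}

We need only a crude symbol calculus. Call a function on $T^*X$ \emph{tame} if it is supported in $\{d(z,x)\le C\log\Lambda,\ |\xi|\le C\}$ and, in the charts, each of its $\xi$-derivatives has $C^\alpha$ norm bounded by a power of $\Lambda$. Write $A\equiv B$ if $\|A-B\|_{L^2\to L^2}\le h^\alpha\Lambda^C$ for some $C$.

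For tame $a$ supported well inside a chart, let $\Op(a)=a(z,hD)\zeta$, where $\zeta$ is a cutoff to the chart. Its kernel is $h^{-n}\check a(z,(z-w)/h)\zeta(w)$. A change of chart alters $z-w$, regarded as a vector at $z$, by $O(|z-w|^2)$, and alters the density by a factor $1+O(|z-w|)$. By Schur's test, $\Op(a)$ is therefore independent of the chart modulo $\equiv$. We extend $\Op$ to all tame symbols by a partition of unity with at most $\Lambda^C$ relevant terms.

\begin{lem}\label{calc}
Let $a,b$ be tame.
\begin{itemize}
\item[(i)] $\Op(a)\Op(b)\equiv\Op(ab)$ and $\Op(a)^*\equiv\Op(\bar a)$.
\item[(ii)] If $a\ge-\Lambda^{-k}$, then $\operatorname{Re}\Op(a)\ge-2\Lambda^{-k}-h^\alpha\Lambda^{C_k}$.
\item[(iii)] Suppose that $a$ is supported in one chart and is smooth there, with each derivative bounded by a power of $\Lambda$. If it is quantized in that chart, then
\[
\big\|\big(\tfrac i2[H,\Op(a)]-\Op(Va)\big)u\big\|\le h^\alpha\Lambda^C(\|u\|+\|h^2\Delta_gu\|).
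\]
\end{itemize}
\end{lem}

\begin{proof}
For (i), replace the base point $w$ by $z$ in the relevant kernels. The error carries a factor $|z-w|^\alpha$, so Schur's test applies.

For (ii), put $\gamma=(2\Lambda^{-k})^{1/2}$. The symbol $b=\sqrt{a+\gamma^2}-\gamma$ is tame, and $(\gamma+\Op(b))^*(\gamma+\Op(b))\equiv\gamma^2+\Op(a)$.

For (iii), write $\Delta_g=g^{ij}D_iD_j+b^jD_j$ with $b^j\in C^\alpha$, and let $A=\Op(a)$. By ellipticity, $\|u\|+\|h^2\Delta_gu\|$ controls $hDu$ and $h^2D^2u$ in the chart. Since $[b^j,A]\equiv0$ and $h[D_j,A]\equiv0$, the first-order term is negligible. For the principal part,
\[
h[g^{ij}D_iD_j,A]=h^{-1}[g^{ij},A]\,h^2D_iD_j+hg^{ij}[D_iD_j,A].
\]
Taylor's formula gives $h^{-1}[g^{ij},A]\equiv i\Op(\partial_zg^{ij}\cdot\partial_\xi a)$, and the last term is $\equiv-2i\Op(g^{ij}\xi_i\partial_{z_j}a)$. These combine to $-2i\Op(Va)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{long}]
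\emph{Step 1: replacing the point masses.} On a small fixed ball in the chart at $y$, the metric agrees with one to which Lemma \ref{trace} applies. Let $\zeta$ be a cutoff to this ball, and define the real function $f_y$ on $X$ by $\int vf_y\,dv_g=\beta(hD)(\zeta v)(0)$. We claim that, with $N=N_0+1$,
\begin{equation}\label{src}
\|\langle H\rangle^{-1}f_y\|\le C\lambda^{\frac{n-1}2},\qquad\|\langle H\rangle^{-N}(\delta_y-f_y)\|\le C\lambda^{\frac n2-1}.
\end{equation}
The first bound is dual to Lemma \ref{trace}. For the second, let $\|\langle H\rangle^Nv\|\le1$. By \eqref{ell}, $(\Delta_{g_E}-\lambda^2)(\zeta v)=O(\lambda^{\frac n2+1}(1+\lambda|z|))$. The kernel $k$ of $(1-\beta(hD))(\Delta_{g_E}-\lambda^2)^{-1}$ satisfies $\int(1+\lambda|z|)|k|\le Ch^2$, and the claim follows.

Let $\hat\chi(\sigma)=\int\chi(t)e^{-it\sigma}dt$. Since $H/2=(P-\lambda)+\frac h2(P-\lambda)^2$, the functions $W_{\lambda,\tau}(P)$ and $\frac12\hat\chi(\tau H/2)$ differ by $O(h\Lambda^C\langle H\rangle^{-2N})$. Hence \eqref{src} gives
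\[
W_{\lambda,\tau}(P)(x,y)=\tfrac12(\hat\chi(\tau H/2)f_y,f_x)+O(\Lambda^C\lambda^{n-\frac32}).
\]
By splitting $\chi$ and taking complex conjugates, we may assume that $\operatorname{supp}\chi\subset[\frac12,2]$. With $\chi_\tau=\tau^{-1}\chi(\cdot/\tau)$ and $f=\lambda^{-\frac{n-1}2}f_y$, put
\[
u(t)=\int_0^\infty\chi_\tau(s-t)e^{-isH/2}f\,ds,\qquad-2\tau\le t\le0 .
\]
Then $u(-2\tau)=0$ and $\partial_tu=-\frac i2Hu+\chi_\tau(-t)f$. Integration by parts in $s$, together with \eqref{src} and $\|f\|\le C\lambda^{1/2}$, gives
\[
\|u(t)\|+\|h^2\Delta_gu(t)\|\le C\Lambda,\qquad\|\langle H\rangle u(0)\|\le C\Lambda^2 .
\]
We must show that $|(u(0),f_x)|\le C\Lambda^{-1}\lambda^{\frac{n-1}2}$.

\emph{Step 2: removing one direction.} By Lemma \ref{cap}, we can rotate the chart at $x$ so that no path starting over $y$, of cost at most $4\eta$ and duration in $[\tau/2,2\tau]$, ends in
\[
\Sigma=\{(x,\xi):|\xi'|\ge\theta,\ |\xi|\le2R_0\}.
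\]
Write $\beta=b_0+b_1$, where $b_0$ has width $\theta$, and $0\le b_1\le1$ is supported in $|\xi'|\ge\theta$. By Lemma \ref{trace}, the contribution of $b_0$ to $(u(0),f_x)$ is at most $C\theta^{1/2}\Lambda^2\lambda^{\frac{n-1}2}$, which is acceptable.

Let $0\le\zeta_\eta\le1$ be a cutoff to $|z|\le c\eta$, and put $v=b_1(hD)(\zeta_\eta u(0))$. The contribution of $b_1$ is $v(0)+O(h^\infty)$. By \eqref{comm} and Lemma \ref{trace} with a source of width $1$,
\[
|v(0)|^2\le\Lambda^{C_2}\lambda^{n-1}\|v\| .
\]
So it suffices to prove $\|v\|\le\Lambda^{-C_2-2}$.

\emph{Step 3: an escape function.} For $-2\tau\le t\le0$, let $\mathsf c(t,p)$ be the infimum of the costs of paths on $[t,0]$ from $p$ to $\Sigma$. Put
\[
q=\max\{0,\min\{1,3-\mathsf c/\eta\}\}.
\]
A path may begin with a jump or by standing still, so $q$ is $C/\eta$-Lipschitz in $(t,p)$. It may also be extended backward along an integral curve at no cost, so $(\partial_t+V)q\le0$ almost everywhere. The support of $q(t,\cdot)$ is as required of a tame symbol. Moreover, $q(0,\cdot)=1$ on the support of $\zeta_\eta b_1$, and $q(t,\cdot)=0$ over $B(y,\eta)$ for $t\le-\tau/2$.

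Let $(\psi_j)$ be a partition of unity subordinate to the charts, with bounded overlap and bounded $C^2$ norms. Let $q_j$ be the mollification of $\psi_jq$ in the variables $(z,\xi)$ of the $j$th chart, at a scale $\eta'=\Lambda^{-C_3}\ll\eta$. Since $V\in C^\alpha$,
\[
(\partial_t+V)q_j\le(V\psi_j)q+C(\eta')^\alpha/\eta .
\]
Let $k$ be large and put $\tilde q=\sum q_j$. Because $\sum V\psi_j=0$, we can choose $C_3$ so that
\[
(\partial_t+V)\tilde q\le\Lambda^{-k}\ \text{ for a.e. }t,\qquad\tilde q(0,\cdot)\ge\tfrac12(\zeta_\eta b_1)^2 .
\]
Let $A(t)=\sum\Op(q_j(t))$, with each term quantized in its own chart. When $\chi_\tau(-t)\ne0$, every $q_j$ vanishes over $B(y,\eta/2)$, so $Af$ and $A^*f$ are $O(h^\infty)$. Lemma \ref{calc} now gives
\[
\tfrac d{dt}\operatorname{Re}\langle Au,u\rangle=\operatorname{Re}\big\langle(\partial_tA+\tfrac i2[H,A])u,u\big\rangle+O(h^\infty)\le C\Lambda^{2-k}+h^\alpha\Lambda^{C_k}.
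\]
Integrating over $[-2\tau,0]$ and using Lemma \ref{calc} once more, we get $\|v\|^2\le C\Lambda^{3-k}+h^\alpha\Lambda^{C_k'}$. It remains to choose $k$ large and then $\ve_1$ small.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S5}

In this section, constants may depend on $(M,g_0)$, and geometric quantities refer to $g_0$ unless stated otherwise. Let $r_0=\frac1{10}\min\{1,\inj(M)\}$, and fix a nonzero $\chi\ge0$ in $C_c^\infty(r_0/4,r_0/2)$. We use two small constants $\rho$ and $\nu$, chosen in this order, and put
\[
h=1/\lambda,\qquad\delta=(\nu\lambda)^{-1/2},\qquad t_0=\log(\rho/\delta),\qquad N=e^{2t_0}.
\]
Until $\nu$ is fixed, constants are independent of it, and $\lambda$ is large in terms of $\rho$ and $\nu$.

We call the lifts of $x$ to $\mathbb H^2$ \emph{orbit points}. By packing, a sector of angle $\vartheta$ contains at most
\begin{equation}\label{pack}
C(1+\vartheta e^t)
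\end{equation}
orbit points at distance $t+O(1)$ from its vertex. Let $\mathcal L$ be the set of unoriented geodesic loops $\gamma$ at $x$ with length $L_\gamma\in[2t_0,2t_0+1]$, and put
\[
a_\gamma=e^{t_0-L_\gamma/2}(\chi*\chi)(L_\gamma-2t_0)\,e^{i\lambda L_\gamma}.
\]
The number of orbit points within distance $t$ of a fixed point is asymptotic to a positive multiple of $e^t$ \cite{Hub}. Hence $\#\mathcal L\le CN$, and $|a_\gamma|\ge c$ for at least $cN$ loops. Below, tensors are integrated along geodesics using parallel transport.

\begin{lem}\label{pert}
There are $\rho,A,c>0$ such that, for large $\lambda$, some real $q\in C^\infty(M)$ vanishes on $B(x,r_0)$ and has the following properties for $0\le k\le4$.
\begin{itemize}
\item[(i)] $|\delta^k\nabla^kq|\le A\delta^{-1/2}$.
\item[(ii)] $|\int_I\delta^k\nabla^kq|\le A$ for every geodesic segment $I$ of length at most $1$.
\item[(iii)] $|\int_I\delta^k\nabla^kq|\le A(1+j)^{-2}$ if $j\ge0$ is an integer and $I$ is a segment of a unit speed ray from $x$ whose parameters lie in $[t_0-j,t_0-j+1]$.
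\item[(iv)] $\big|\sum_{\gamma\in\mathcal L}a_\gamma\exp(i\int_\gamma q)\big|\ge cN$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: selecting loops.} Let $[p,p']$ be a lift of a loop in $\mathcal L$. Call the loop \emph{good} if every orbit point $z\ne p,p'$ within $t_0+5$ of the midpoint is at distance at least $\rho^{1/2}e^{-d(z,\{p,p'\})/2}$ from the line through $p$ and $p'$.

Suppose that this fails at $z$, with $p$ the nearer endpoint. Then $d=d(z,p)\le t_0+C$, and the direction of the loop at $p$ lies in one of two arcs of length $C\rho^{1/2}e^{-3d/2}\gg1/N$. Applying \eqref{pack} and summing over $z$, we see that at most $C\rho^{1/2}N$ loops are not good. So, for small $\rho$, there are a set $S$ of good loops and a complex number $\zeta$ of modulus one with
\[
\#S\ge cN,\qquad\operatorname{Re}(\zeta a_\gamma)\ge c\quad(\gamma\in S).
\]

\emph{Step 2: tubes.} Fix a real $\psi$ with $\psi(0)=1$ that is the tenth derivative of a test function. For $\gamma\in S$, let $q_\gamma$ be the periodization of $\chi_\gamma(s)\psi(y/\delta)$, in Fermi coordinates $(s,y)$ along a lift. Here $\chi_\gamma$ is a translate of a fixed bump function with integral $1$. We place its support in an interval of length $r_0$, within distance $1$ of the midpoint, on which $\gamma$ avoids $B(x,2r_0)$.

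Let $\sigma$ be a lift of $\gamma\in S$. Let $\sigma'\ne\sigma$ be a lift of any loop in $\mathcal L$ that meets the tube around $\sigma$, at an angle $\vartheta$ to the $s$-direction, and put $\Theta=1+\vartheta/\delta$. The segment $\sigma'$ does not end in the tube. Ten integrations by parts therefore show that the integral of the tube function over $\sigma'$ is $O(\Theta^{-10})$.

Let the nearer endpoint $z$ of $\sigma'$ be at distance $t_0-j$ from the meeting point. We claim that
\begin{equation}\label{sep}
\Theta\ge c\rho^{-1/2}e^{j/2}.
\end{equation}
Indeed, $z$ is within $C\Theta\delta e^{t_0-j}=C\Theta\rho e^{-j}$ of the line through $\sigma$. If this quantity exceeds $1$, then \eqref{sep} holds. Otherwise $z$ is within $j+C$ of an endpoint of $\sigma$, and goodness gives \eqref{sep}, unless $z$ is itself an endpoint of $\sigma$. In that case $j\le2$, and we argue in the same way with the other endpoint of $\sigma'$.

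Fix $j$ up to $O(1)$ and $\Theta$ up to a factor of $2$. By \eqref{pack}, each $\sigma$ has at most $C\Theta^2e^j\le C\Theta^4$ partners $\sigma'$, and each $\sigma'$ has at most $C\Theta^2$ partners $\sigma$. For $\epsilon\in\R^S$, write $q=\sum\epsilon_\gamma q_\gamma$, and put $\epsilon_\gamma=0$ for $\gamma\notin S$. Schur's test and \eqref{sep} give
\[
\sum_{\gamma\in\mathcal L}\Big|\int_\gamma q-\epsilon_\gamma\Big|^2\le C\rho^2|\epsilon|^2 .
\]
We now fix $\rho$ so small that this implies
\begin{equation}\label{coerc}
\Big|\sum_{\gamma\in\mathcal L}a_\gamma\Big(\int_\gamma q\Big)^2\Big|\ge c|\epsilon|^2 .
\end{equation}

The same integration by parts shows that two tubes meeting with parameter $\Theta$ contribute $O(\delta\Theta^{-10})$ to $((\delta^2\Delta)^kq_\gamma,q_{\gamma'})$. Each tube meets at most $C\Theta^2$ tubes with parameter at most $\Theta$. Hence $\|\delta^k\nabla^kq\|\le C_k\delta^{1/2}|\epsilon|$ for every $k$. The trace and Sobolev inequalities at scale $\delta$ then give, for segments $I$ of length at most $1$,
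\begin{equation}\label{bessel}
\|\delta^k\nabla^kq\|_{L^2(I)}+\delta^{1/2}\|\delta^k\nabla^kq\|_\infty\le C_k|\epsilon| .
\end{equation}

\emph{Step 3: choosing the coefficients.} Let $\mathcal F$ be the set of linear functionals of $\epsilon$ consisting of $0$ and the components, for $k\le4$, of
\[
\delta^{k+\frac12}\nabla^kq(z),\qquad\int_I\delta^k\nabla^kq,\qquad(1+j)^2\int_{I_j}\delta^k\nabla^kq .
\]
Here $z\in M$, $I$ is as in (ii), and $I_j$ is as in (iii).

By \eqref{bessel}, the unweighted functionals have bounded norm. For $e\le1$, they change by $O(e)$ in norm if the point or geodesic is moved by $e\delta$, or if an endpoint is moved along the geodesic by $e^2$. So they have an $e$-net of size $C\delta^{-2}e^{-6}$. For the segments $I_j$, the geodesics form a one-parameter family of length at most $C\exp(-j)/\delta$, so the size improves to $C\exp(-j)\delta^{-2}e^{-6}$. Insert the weights and sum over $j$. For every $l\in\mathbb Z$, this gives a $2^{-l}$-net of $\mathcal F$ that contains $0$ and has at most $C\delta^{-2}2^{6l}$ other elements.

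Let $\epsilon$ be a standard Gaussian vector. Join each nonzero element of the $l$th net to a nearest element of the $(l-1)$st, and require their difference, evaluated at $\epsilon$, to be at most $A'2^{-|l|/2}$ in modulus. \v Sid\'ak's inequality \cite{Sid} states that the centered Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. So all these requirements hold with probability at least
\[
\exp\Big(-C\delta^{-2}\sum_{l\in\mathbb Z}2^{6l}\varphi\big(A'2^{l-1-|l|/2}\big)\Big),\qquad\varphi(t)=-\log\mathbb P(|\epsilon_\gamma|\le t).
\]
The sum converges, and it tends to $0$ as $A'\to\infty$. On the other hand, $\mathbb P(|\epsilon|^2<\frac12\#S)\le e^{-c\#S}$, and $\#S\ge c\rho^2\delta^{-2}$. For a large fixed $A'$, some $\epsilon$ therefore meets all the requirements and has $|\epsilon|^2\ge cN$. Summing along chains gives (i)--(iii).

By (iii), applied from both ends of a loop, $|\int_\gamma q|\le CA$. So $F(s)=N^{-1}\sum a_\gamma\exp(is\int_\gamma q)$ satisfies $|F'''|\le CA^3$, while $|F''(0)|\ge c$ by \eqref{coerc}. Taking a second difference shows that $|F(s)|\ge c'$ for some $|s|\le1$. Replacing $q$ by $sq$ gives (iv).
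\end{proof}

We set $g=g_\lambda=(1+2hq)g_0$. Since $h=\nu\delta^2$, property (i) gives $\|hq\|_{C^{1,\alpha}}\le C\nu\delta^{\frac12-\alpha}$ for $\alpha\le\frac12$. This proves (G) and the convergence claimed in Theorem \ref{T3}.

\begin{lem}\label{adm}
If $\nu$ is small, then $g$ has no conjugate points and satisfies \textup{(H)} with a constant independent of $\lambda$.
\end{lem}

\begin{proof}
Given a $g$-geodesic, choose coordinates on $\mathbb H^2$ with $g_0=ds^2+e^{2s}dy^2$, in which it starts at the origin tangent to $\partial_s$. Write it as a graph $y(s)$, and consider the maximal interval in $[0,1]$ on which $|y'|\le\delta$.

Let $F$ be either $\delta\partial_yq$ or $\delta^2\Delta_{g_0}q$, and put $G(s,y)=\int_0^sF(s',y)\,ds'$. The lines $y=\text{const}$ are $g_0$-geodesics, so (ii) gives $|G|+\delta|\partial_yG|\le C$. Hence
\begin{equation}\label{graph}
\int_0^sF(s',y(s'))\,ds'=G(s,y(s))-\int_0^s\partial_yG\cdot y'\,ds'=O(1).
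\end{equation}
The momentum $p=(1+2hq)^{1/2}e^{2s}y'(1+e^{2s}y'^2)^{-1/2}$ satisfies $p'=h\partial_yq+O(\delta^2)$, by the Euler--Lagrange equation and (i). So \eqref{graph} gives $|y'|\le C\nu\delta\le\delta/2$, and the interval is all of $[0,1]$.

By (i), the Gauss curvature of $g$ is $-1+k$, with $k=h\Delta_{g_0}q+O(\delta)$, and $g$-arclength along the graph is $(1+O(\delta^{3/2}))\,ds$. Thus \eqref{graph} shows that $|\int k|\le C\nu$ over every $g$-geodesic segment of length at most $\frac12$.

Along a unit speed $g$-geodesic, let $k_1(t)$ be the mean of $k$ over $[t,t+\frac12]$. Then $k=k_1+b'$ with $|k_1|+|b|\le C\nu$. The Riccati equation $u'+u^2=1-k$ becomes $(u+b)'=1-k_1-u^2$. For small $\nu$, it preserves the condition $\frac12\le u+b\le\frac32$ in forward time. So every ray carries a positive Jacobi field with bounded logarithmic derivative, and Lemma \ref{jacobi} applies.
\end{proof}

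Let $H=h\Delta_g-\lambda$, and let $v_0=(\sinh r)^{-1/2}\chi(r)e^{i\lambda r}$, where $r$ is the distance from $x$.

\begin{lem}\label{return}
If $\nu$ is a sufficiently small constant, then $|(e^{-it_0H}v_0,v_0)|\ge c>0$ for all large $\lambda$.
\end{lem}

\begin{proof}
In polar coordinates $(r,\vartheta)$ about an orbit point, put
\[
\Phi(r,\vartheta)=\int_0^rq(s,\vartheta)\,ds,\qquad w(t)=(\sinh r)^{-1/2}\chi(r-t)e^{i\lambda r+i\Phi}.
\]
The derivative $\partial_\vartheta^kq(s,\vartheta)$ is a combination of components of $\nabla^lq$, $l\le k$, whose coefficients are polynomials of degree $k$ in $\sinh s$ and $\cosh s$. So (iii) and integration by parts give, for $r_0/4\le r\le t_0+1$,
\begin{equation}\label{phi}
|\Phi|\le C,\qquad|(\delta\,\partial_\vartheta/\sinh r)^k\Phi|\le C\langle t_0-r\rangle^{-2}\quad(1\le k\le4).
\end{equation}
By (i), the corresponding derivatives that contain a factor $\delta\partial_r$ are $O(\delta^{1/2})$.

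Let $\Pi$ denote periodization. If $0\le t\le t_0$ and $B$ is supported where $r-t\in\operatorname{supp}\chi$, we claim that
\begin{equation}\label{orth}
\|\Pi(e^{i\lambda r}B)\|_{L^2(M)}\le C\sum_{k\le2}\|\delta^k\nabla^kB\|_{L^2(\mathbb H^2)}.
\end{equation}
On a small disc, the terms of the sum correspond to orbit points at distance $t+O(1)$. Suppose that two of these points subtend an angle $\vartheta\ge Ce^{-t}$. Then the difference of their distance functions has gradient comparable to $\vartheta$ and higher derivatives $O(\vartheta)$. Two integrations by parts in the cross term gain $(\lambda\delta\vartheta)^{-2}\le(e^t\vartheta)^{-2}$. Now \eqref{pack} and Schur's test give \eqref{orth}.

Since $(1+2hq)H=h\Delta_{g_0}-\lambda-2q$ and $\partial_r\Phi=q$, a direct computation gives
\[
(1+2hq)\big(i\partial_t-\tfrac12H\big)w=\frac{e^{i\lambda r}}{(\sinh r)^{1/2}}\Big(\frac{h\,\chi(r-t)}{2\sinh^2r}\,\partial_\vartheta^2e^{i\Phi}+O(\delta^{1/2})\Big).
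\]
The error keeps its size under two applications of $\delta\nabla$. By \eqref{phi} and \eqref{orth}, the periodized right side has norm at most $C\nu\langle t_0-t\rangle^{-2}+C\delta^{1/2}$. Duhamel's formula gives $\|e^{-it_0H/2}v_0-\Pi w(t_0)\|\le C\nu$. Therefore, with $\Gamma$ the deck group,
\[
(e^{-it_0H}v_0,v_0)=\sum_{\gamma\in\Gamma}\int_{\mathbb H^2}w(t_0,z)\,w(t_0,\gamma^{-1}z)\,dv_{g_0}(z)+O(\nu).
\]

The phase of each term is $\lambda(r_1+r_2)$, where $r_1,r_2$ are the distances to two orbit points. Let $L$ be the distance between these points. The term vanishes if $L>2t_0+1$. If $L<2t_0$, then $r_1+r_2\ge L+r_0/2$ on the support, and the law of cosines gives $|\nabla(r_1+r_2)|\ge c$. These terms total $O(e^{t_0}(\lambda\delta)^{-4})=o(1)$.

The remaining terms come from loops in $\mathcal L$, each counted twice. In Fermi coordinates along the segment, the support is within bounded distance of the midpoint, $|\partial_y(r_1+r_2)|\ge c|y|$, and $\partial_y^2(r_1+r_2)=2+o(1)$ at $y=0$. On $|y|\lesssim\delta$, rescale and apply stationary phase with large parameter $\lambda\delta^2=1/\nu$. On $|y|\approx2^l\delta$, integrate by parts twice. The resulting errors are $O(\nu\lambda^{-1/2}e^{-t_0})$ for each loop. At $y=0$, the two functions $\Phi$ add up to $\int_\gamma q$. Since $\lambda^{-1/2}e^{-t_0}=\rho\nu^{1/2}/N$, we obtain
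\[
(e^{-it_0H}v_0,v_0)=4\sqrt\pi\,e^{i\pi/4}\,\frac{\rho\nu^{1/2}}N\sum_{\gamma\in\mathcal L}a_\gamma\exp\Big(i\int_\gamma q\Big)+O(\nu).
\]
By (iv), the main term has modulus at least $c\nu^{1/2}$, which dominates the error when $\nu$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $\nu$ as in Lemmas \ref{adm} and \ref{return}, and let $m=m_{\chi,\lambda}$. The metrics $g$ and $g_0$ agree on $B(x,r_0)$. Finite propagation speed and the short-time parametrix for $g_0$ therefore give $m(P)\delta_x=c_0\lambda^{1/2}v_0+O_{L^2}(\lambda^{-1/2})$, with $c_0\ne0$. Put $F(s)=m(s)^2e^{-it_0(hs^2-\lambda)}$. By Lemma \ref{return},
\[
\Big|\int F(s)\,dE_s(x,x)\Big|\ge c\lambda .
\]
The Euclidean term contributes
\[
\frac1{2\pi}\int_0^\infty F(s)s\,ds=\frac\lambda4(\chi*\chi)(-2t_0)+O(t_0)=O(\log\lambda).
\]
Since $|F'(s)|\le Ct_0\langle s-\lambda\rangle^{-10}$, integration by parts gives
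\[
\int_0^\infty\langle s-\lambda\rangle^{-10}|R_s(x,x)|\,ds\ge\frac{c\lambda}{\log\lambda}.
\]
Theorem \ref{T2} applies to $g$ uniformly in $\lambda$. So, for a large fixed $C$, the range $|s-\lambda|>C$ contributes at most half of the right side, and the theorem follows.
\end{proof}

\appendix
\section{Verification of Admissibility}\label{AppA}

\begin{lem}\label{jacobi}
Property \textup{(H)} holds if all geodesics of $X$ minimize and the maps $v\mapsto\exp_p(tv)$ are $Ce^{Ct}$-Lipschitz on unit spheres. For a smooth metric, both conditions hold if every ray carries an invertible normal Jacobi tensor $B$ with $B(0)=I$, $B'B^{-1}$ symmetric, and $\|B(t)^{\pm1}\|\le Ce^{Ct}$.
\end{lem}

\begin{proof}
Straighten the corners of the broken geodesic one at a time, starting from the last and keeping the length fixed. Straightening a corner of angle $\omega_j$ moves the endpoint by at most $Ce^{CL}\omega_j$. The final curve minimizes, and (H) follows.

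For the second statement, the Jacobi tensor with initial data $(0,I)$ is
\[
B(t)\int_0^t(B^*B)^{-1}ds .
\]
It is invertible for $t>0$ and has norm at most $Ce^{Ct}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}\textup{(a)--(c)}]
In cases (b) and (c), compactness gives charts of fixed size with bounded $C^{1,\alpha}$ norm. In case (a), $X$ has infinite injectivity radius. Anderson \cite{And} showed that a bound on $|\mathrm{Ric}|$ and a lower bound on the injectivity radius give harmonic charts of fixed size with bounded $C^{1,\alpha}$ norm, for every $\alpha<1$. In each case, a linear and then a quadratic change of coordinates gives (G). It remains to prove (H).

(a) We use the classical Riccati argument; compare \cite{Gre,Bon}. Along a geodesic, let $B$ be the Jacobi tensor with $B(-1)=0$ and $B(0)=I$, and put $U=B'B^{-1}$. Then $U$ is symmetric and defined for $t>-1$, and
\[
(\operatorname{tr}U)'+|U|^2\le n-1 .
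\]
So $u=\operatorname{tr}U/(n-1)$ satisfies $u'+u^2\le1$. Hence $u(t)\le\coth(t+1)$. Also $u\ge-1$, since otherwise $u$ would blow up in finite time. Integrating the displayed inequality gives $\int_0^t|U|^2\le C(1+t)$. Therefore $\|B(t)^{\pm1}\|\le\exp\int_0^t|U|\le Ce^{Ct}$, and Lemma \ref{jacobi} applies.

(b) The geodesic vector field is Lipschitz, so Gronwall's inequality and Lemma \ref{jacobi} apply.

(c) The space $X$ is $\mathrm{CAT}(0)$ \cite[II.4.1]{BH}. Minimizers are $C^1$, so Alexandrov angles agree with Riemannian angles. We may assume that $\omega<1$. Let $z_0,z_1,\dots$ be the vertices and let $\omega_j$ be the turning angle at $z_j$. Put $\varphi_j=\pi-\angle_{z_j}(z_0,z_{j+1})$ for $j\ge1$, so that $\varphi_1=\omega_1$. Angle sums in triangles are at most $\pi$, so $\varphi_{j+1}\le\varphi_j+\omega_{j+1}$, and hence $\varphi_j\le\omega$. The law of cosines gives
\[
d(z_0,z_{j+1})\ge d(z_0,z_j)+d(z_j,z_{j+1})\cos\omega .
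\]
Thus the endpoints are at distance at least $L\cos\omega\ge L-L\omega$.
\end{proof}

\section{A $C^1$ Counterexample}\label{AppB}

\begin{prop}
In every dimension $n\ge2$, there is a closed manifold with a locally $\mathrm{CAT}(0)$ metric of class $C^1$, and a point $x$ at which $R_\lambda(x,x)$ is not $O(\lambda^{n-1}/\log\lambda)$.
\end{prop}

\begin{proof}
Take a large flat surface of genus two with a single cone point, of angle $6\pi$. Replace a neighborhood of that point by a cap $dr^2+f(r)^2d\vartheta^2$ centered at $x$. Here $f$ is convex, smooth for $r>0$, equal to $r+r^2|\log r|^{-1/2}$ near $0$, and eventually affine with slope $3$. The metric is $C^1$. It is locally $\mathrm{CAT}(0)$, because it is a uniform limit of smooth nonpositively curved metrics.

Let $p_t$ be its heat kernel and $k_t(r)$ the Euclidean heat kernel. The function $b=f'/f-1/r$ is nonnegative, and it is comparable to $|\log r|^{-1/2}$ near $0$. Duhamel's formula, localized to the cap, gives
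\[
k_t(0)-p_t(x,x)=\int_0^t\!\!\int b\,|\partial_rk_{t-s}|\,p_s(x,\cdot)\,dv_g\,ds+O(e^{-c/t}).
\]
Restrict the integral to $t/3\le s\le2t/3$ and $\sqrt t\le r\le2\sqrt t$, where $p_s\ge c/t$ by the Gaussian lower bound \cite{Aro}. This gives
\[
1-4\pi t\,p_t(x,x)\ge c\,t^{1/2}|\log t|^{-1/2}.
\]
The same relative error persists on the product with a flat $(n-2)$-torus. If $R_\lambda(x,x)$ were $O(\lambda^{n-1}/\log\lambda)$, then integrating $e^{-t\lambda^2}$ against $dE_\lambda(x,x)$ would give a relative error $O(t^{1/2}|\log t|^{-1})$, a contradiction.
\end{proof}

\end{document}
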